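# The mixing time of the single- and multi-species ASEP on a cycle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the partially asymmetric exclusion process with $k$ particles on a cycle of length $N$ has mixing time of order $N^2/\sqrt{\min(k,N-k)}$ and has no cutoff. This settles a conjecture of Lacoin and Peres, previously known only for totally asymmetric jumps. We also find the order of the mixing time for any fixed number of species and for $N$ distinct species. Finally, we prove a lower bound on the spectral gap, of the order predicted by the Bethe ansatz, uniformly in the number of species.

## 1. Introduction

Fix $q\in(0,1)$ and let $N\ge3$. Each site of $\mathbb Z_N$ carries a species in $\{1,\dots,M\}$, where $M\ge2$ and species $i$ occurs $n_i\ge1$ times. Each bond $(x,x+1)$ has two independent Poisson clocks, of rates $1$ and $q$. When the first rings, the larger of the two species on the bond is placed on the right. When the second rings, it is placed on the left. The case $M=2$ is the ordinary ASEP, with $k=n_2$ particles.

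Let $d(t)$ be the worst-case total variation distance to stationarity, and put
$$t_{\rm mix}(\varepsilon)=\inf\{t:d(t)\le\varepsilon\},\qquad \kappa=\min(n_1,n_M).$$

Tracy and Widom [TW] gave a Bethe ansatz formula for the transition probabilities of this process on $\mathbb Z$. We ask how long a large system remembers its initial state. Bethe ansatz calculations predict the KPZ relaxation time $N^{3/2}$ at positive density, both for one type of particle [GS] and for several [AKSS].

**Previous results.** For $M=2$, Peres conjectured that the mixing time has order $N^{3/2}$ at half filling, without cutoff. Lacoin conjectured the order $N^2/\sqrt\kappa$, without cutoff, for every $k$. Both conjectures are recorded in [SS].

- Fill [F] proved the upper bound $O(N^3)$ by comparison with the symmetrized chain. Such comparisons cannot go below the diffusive scale $N^2$.
- Schmid and Sly [SS] proved the conjecture for $q=0$. They use the exact representation by last passage percolation, which is not available for $q>0$.
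- Aggarwal, Corwin and Schmid [ACS] recently proved that the height function converges to the periodic KPZ fixed point for all $q<1$. They list the mixing conjecture as open.

The main difficulty is the upper bound. As noted in [L], a lower bound of order $N^{3/2}$ can be deduced from known fluctuation results.

**Theorem 1.** Fix $q\in(0,1)$.

**(a)** There are $c,C>0$, depending only on $q$, such that any two configurations with the same species counts, run with the same clocks, satisfy
$$\mathbb P(\sigma_t\ne\sigma'_t)\le C\min(M,\kappa)\,\exp(-c\sqrt\kappa\,t/N^2).$$
Hence $d(t)$ obeys the same bound, and every nonzero eigenvalue of the generator has real part at most $-c\sqrt\kappa/N^2$.

**(b)** For each $\varepsilon>0$ there are $c_\varepsilon>0$ and $N_\varepsilon$ such that $d(c_\varepsilon N^2/\sqrt\kappa)\ge1-\varepsilon$ whenever $N\ge N_\varepsilon$.

**(c)** For each $\tau>0$ and $M$ there are $p>0$ and $\kappa_0$ such that $d(\tau N^2/\sqrt\kappa)\le1-p$ whenever $\kappa\ge\kappa_0$. For $M=2$ one can take $\kappa_0=1$.

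Thus, for fixed $M$ and $\varepsilon\in(0,1)$,
$$t_{\rm mix}(\varepsilon)\asymp N^2/\sqrt\kappa .$$
By (b) and (c), there is no cutoff, and not even pre-cutoff, if $M=2$, or if $M$ is fixed and $\kappa\to\infty$. This proves the conjecture. For $N$ distinct species (biased card shuffling on a cycle) we get $t_{\rm mix}\asymp N^2$.

When both $M$ and $\kappa$ grow, our bounds differ by a factor $\log\min(M,\kappa)$. We do not prove a matching upper bound on the spectral gap.

**Method.** We couple two arbitrary configurations in four stages.

1. Both become nearly flat (§4).
2. Both become trapped, site by site, between the two layers of a stationary system with second-class particles (§5).
3. That system forms a high tent, with all its second-class particles near the bottom (§§7–8).
4. The shock at the bottom of the tent destroys every discrepancy (§6).

The KPZ scale enters through an elementary variance bound (§3). We use no contour integrals and no KPZ limit theorems.

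Several ingredients come from earlier work:

- Gärtner's transform [G];
- the Hecke algebra description of the ASEP and its colour-position symmetry [BoB, Bu, BP];
- the use of the relative order of second-class particles [BS, QS];
- comparison with nearby stationary densities [CP];
- the matrix and queueing descriptions of stationary measures [DJLS, Ma].

We prove the versions that we need.

## 2. Height functions

Until §9 there is only one type of particle. A *path* is a function $h:\mathbb Z\to\mathbb R$ with increments $\pm1$. Its configuration $\eta$ is defined by $h(x)-h(x-1)=2\eta(x)-1$. The two clocks at $x$ act on a path, at all $y\equiv x \pmod N$, by
$$h(y)\leftarrow\max(h(y-1),h(y+1))-1\quad(\text{rate }1),$$
$$h(y)\leftarrow\min(h(y-1),h(y+1))+1\quad(\text{rate }q).$$
So peaks flip down at rate $1$ and valleys flip up at rate $q$. All paths, periodic or not, are run with the same clocks. The evolution commutes with adding constants. It preserves the order $h\le h'$. It also preserves the order $\eta\le\eta'$, which says that $h'-h$ is nondecreasing.

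Let $\mathcal H_j$ be the set of paths whose configuration is $N$-periodic with $j$ particles per period. The uniform law $\pi_j$ on these configurations is stationary. Reflecting paths preserves the dynamics and exchanges $\mathcal H_k$ with $\mathcal H_{N-k}$, so we assume $1\le k\le N/2$. Put
$$s_j=\sqrt{\frac{j(N-j)}N},\qquad s=s_k,\qquad T=\frac{N(N-1)}{(1-q)s}\asymp\frac{N^2}{\sqrt k},$$
$$\ell_j(y,t)=\Big(\frac{2j}N-1\Big)y-\frac{2(1-q)j(N-j)}{N(N-1)}\,t,\qquad v_j=(1-q)\frac{N-2j}{N-1}.$$
For $t=\tau T$ and any integer $m$,
$$\ell_{j+m}(y,t)-\ell_j(y,t)=\frac{2m}{N}(y-v_jt)+\frac{2\tau m^2}{s},\qquad (v_j-v_{j+m})t=\frac{2\tau m}{s}N.\tag{1}$$

For $h\in\mathcal H_j$, the function $\hat h=h-\ell_j(\cdot,0)$ is periodic. We call $h$, or its configuration, *$B$-flat* if $\operatorname{osc}\hat h\le Bs$, where $\operatorname{osc}=\max-\min$.

We use two standard facts about sampling without replacement. First,
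$$\mathbb E_{\pi_j}(\operatorname{osc}\hat h)^2\le Cs_j^2.\tag{2}$$
To see this, apply Doob's inequality to the martingale $(\hat h(x)-\hat h(0))/(N-x)$ on each half of the cycle. Second, under $\pi_j$, the process $(\hat h(\lfloor N\cdot\rfloor)-\hat h(0))/(2s_j)$ converges to a Brownian bridge as $s_j\to\infty$ [Bi, Theorem 24.1].

**Conventions.** The constants $c,C$ depend only on $q$. We say that $j$ is *near $k$* if $|j-k|\le As$ for some fixed $A$. In that case $s_j/s\to1$ as $s\to\infty$. "For large $s$" means that $s$ exceeds a threshold. The threshold may depend on $A$ and on all other fixed parameters, but not on $N$ or on the configurations. *No other constant produced by a lemma depends on $A$.*

Suppose $j$ is near $k$ and $\operatorname{osc}\hat h=O(s)$. Then an arc whose length is a fixed fraction of $N$ contains at least order $s^2$ particles and order $s^2$ holes. We can therefore add or remove $O(s)$ particles *evenly* in such an arc. This means that the number in each subarc is proportional to its length, up to a uniform error $o(s)$.

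## 3. Height fluctuations

The order $s_j^3/N^2$ in the next bound agrees with the diffusion constant computed by Derrida and Mallick [DM]. Our proof rests on monotonicity instead of an exact solution.

**Proposition 2.** For $0\le j\le N$ and $t\ge0$ there is a random variable $X_j\ge 0$, determined by the clocks up to time $t$, such that
$$\mathbb EX_j^2\le C(1+s_j^2+s_j^3t/N^2)$$
and, for every path $h$ and every $y$,
$$\inf\big(h-\ell_j(\cdot,0)\big)-X_j\le h_t(y)-\ell_j(y,t)\le\sup\big(h-\ell_j(\cdot,0)\big)+X_j.\tag{3}$$
In particular, $\mathbb EX_j^2\le Cs^2$ when $t\le T$, $j$ is near $k$, and $s$ is large.

*Proof.* Fix $\varphi\in\mathcal H_j$ with $|\hat\varphi|\le1$, and set $X_j=1+\sup_y|\varphi_t(y)-\ell_j(y,t)|$. Monotonicity gives (3). The moment bound is trivial for $j\in\{0,N\}$, so let $0<j<N$.

For $h\in\mathcal H_j$, let $a(h)$ be the mean of $\hat h$ over a period. Put $\bar h=\hat h-a(h)$ and $\omega=\max|\bar h|$. Let $n\le2s_j^2$ be the number of peaks per period, which equals the number of valleys. Write $L$ for the generator and $E$ for expectation under $\pi_j$. Then
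$$La=-2(1-q)n/N,\qquad En=j(N-j)/(N-1).$$
With $J=2(1-q)En/N$, define
$$u(h)=\lim_{t\to\infty}\big(\mathbb E\,a(h_t)+Jt\big)=a(h)+F(\eta).$$
The limit exists because the configuration chain is finite and irreducible. We have
$$Lu=-J,\qquad EF=0,\qquad LF=\tfrac{2(1-q)}N(n-En).$$
The function $u$ is increasing in $h$. Comparing $h$ with a stationary path having the same value of $a$ gives $|F|\le\omega+E\omega$.

For a peak $x$, let $h^x$ be the flipped path. Put
$$\Delta_x=u(h)-u(h^x)\ge0,\qquad D_x=F(\eta)-F(\eta^x)=\Delta_x-2/N.$$
Write $\langle\cdot\rangle=E\sum_{\text{peaks }x\in\mathbb Z_N}(\cdot)$. Multiply $Lu=-J$ by a function $g(\eta)$ and average. Flips preserve $\pi_j$, so
$$\big\langle\Delta_x\,(g(\eta)-qg(\eta^x))\big\rangle=J\,Eg.$$
Take $g=1$, and then $g=\omega$. A flip changes $\omega$ by at most $2$, so (2) gives
$$\langle\Delta_x(\omega+1)\rangle\le Cs_j^3/N.\tag{4}$$

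Let $R=\sum_{y\in\mathbb Z_N}\bar h(y)^2$. Flipping a peak $x$ changes $R$ by $-4\bar h(x)+4(1-1/N)$. Flipping a valley $x$ changes it by $4\bar h(x)+4(1-1/N)$. Let $L_0$ be the symmetric generator that flips every corner at rate $1$. Summation by parts gives
$$L_0R=8(1-1/N)\,n-2\sum_{y\in\mathbb Z_N}(\bar h(y)-\bar h(y-1))^2.$$
The last sum is constant on $\mathcal H_j$. Using $EF=0$ and (4), we get
$$-8(1-1/N)E[Fn]=\big\langle D_x(R(\eta)-R(\eta^x))\big\rangle\le4\big\langle(\Delta_x+2/N)(\omega+1)\big\rangle\le Cs_j^3/N.$$
Consequently
$$\tfrac{1+q}2\langle D_x^2\rangle=-E[F\,LF]=-\tfrac{2(1-q)}NE[Fn]\le Cs_j^3/N^2,$$
and so $\langle\Delta_x^2\rangle\le Cs_j^3/N^2$.

Now start $h$ from stationarity, with $a(h)=0$. The martingale $u(h_t)-u(h)+Jt$ has variance $(1+q)\langle\Delta_x^2\rangle t$. Together with (2) and the bound on $F$, this gives
$$\mathbb E(a(h_t)+Jt)^2\le C(s_j^2+s_j^3t/N^2).$$
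Finally, comparing $\varphi$ with $h$ gives $X_j\le2+\omega(\eta_0)+\omega(\eta_t)+|a(h_t)+Jt|$. ∎

## 4. Every configuration becomes flat

Fix $t$. Let $G(x,\cdot)$ be the evolution at time $t$ of the wedge $-|\cdot-x|$. The two monotonicity properties give
$$h_t(y)\ge h(x)+G(x,y)\quad\text{for every path }h,\tag{5}$$
$$G(x',\cdot)-G(x,\cdot)\ \text{is nondecreasing for }x\le x'.\tag{6}$$
The next lemma provides an approximate converse to (5).

**Lemma 3.** The arrays $(G(x,y))$ and $(G(-y,-x))$ have the same law. Moreover, let $h\in\mathcal H_j$ with $0<j<N$. On an extended probability space there is a path $\tilde h$, with the law of $h_t$, such that
$$\mathbb E\big[q^{-\tilde h(y)/2}\,\big|\,G\big]=\sum_{x\in\mathbb Z}(\eta(x)-\eta(x+1))\,q^{-(h(x)+G(x,y))/2}.\tag{7}$$

*Proof.* Let $w_t:\mathbb Z\to\mathbb Z$ start from the identity. The rate-$1$ clock at $x$ puts the values at $y,y+1$ in decreasing order, for all $y\equiv x$. The rate-$q$ clock puts them in increasing order. Then $w_t$ lies in the affine symmetric group, and $G=G_{w_t}$, where
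$$G_w(x,y)=-\#\{i\le y:w(i)>x\}-\#\{i>y:w(i)\le x\}.$$

Write $w^x$ for $w$ after the swap at $x$. The Hecke algebra of this group has generators $\mathsf T_x$, $x\in\mathbb Z_N$. Its relations are $\mathsf T_x^2=(1-q)\mathsf T_x+q$ and the braid relations. It has a basis $(\mathsf T_w)$ with
$$\mathsf T_w\mathsf T_x=\begin{cases}\mathsf T_{w^x},&w(x)<w(x+1),\\(1-q)\mathsf T_w+q\mathsf T_{w^x},&w(x)>w(x+1),\end{cases}$$
and $\mathsf T_w\mapsto\mathsf T_{w^{-1}}$ is an anti-automorphism. See [H, Chapter 7] and [BjB, §8.3].

The multiplication rule gives $\mathbb E\,\mathsf T_{w_t}=\exp(t\sum_x(\mathsf T_x-1))$. The anti-automorphism fixes this expression, so $w_t$ and $w_t^{-1}$ have the same law. Since $G_{w^{-1}}(x,y)=G_w(y,x)$, the first claim follows from reflection symmetry.

Let $\mathsf T_x$ act on $\mathcal H_j$ as the Markov kernel that flips a peak at $x$ with probability $1$ and a valley at $x$ with probability $q$. A check on two or three consecutive sites shows that these kernels satisfy the Hecke relations. Given $w_t$, sample $\tilde h$ by applying the kernel $\mathsf T_{w_t}$ to $h$. The ASEP generator is $\sum_x(\mathsf T_x-1)$, so $\tilde h$ has the law of $h_t$.

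Define a linear operator $\mathsf K_x$ on functions $z:\mathbb Z\to\mathbb R$. It changes $z$ only at the sites $y\equiv x$, where
$$(\mathsf K_xz)(y)=\sqrt q\,(z(y-1)+z(y+1))-qz(y).\tag{8}$$
For $z=q^{-h/2}$, it multiplies $z(y)$ by $q$ at a peak, by $2-q$ at a valley, and by $1$ otherwise. This is exactly the effect of $\mathsf T_x$ on the expectation of $q^{-h/2}$.

Hence $\mathbb E[q^{-\tilde h/2}\mid w_t]=\mathsf K q^{-h/2}$, where $\mathsf K$ is the composition of the $\mathsf K_x$ along a reduced word for $w_t$. Each swap in a reduced word acts on an increasing pair, so no wedge is ever updated at a valley. Therefore
$$\mathsf Kq^{|\cdot-x|/2}=q^{-G(x,\cdot)/2}.$$
Since $\mathsf K$ has finite range, (7) follows from the identity
$$q^{-h(y)/2}=\sum_x(\eta(x)-\eta(x+1))\,b(x),\qquad b(x)=q^{(|y-x|-h(x))/2}.$$
This series converges because $0<j<N$. To evaluate it, note that $b$ is constant along up-steps to the right of $y$ and along down-steps to the left of $y$. So the terms with $x>y$ telescope to $\eta(y+1)b(y)$, and those with $x<y$ telescope to $(1-\eta(y))b(y)$. Adding the term $x=y$ gives $b(y)$. ∎

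Put $G_j(x,y)=G(x,y)+\ell_j(x,0)-\ell_j(y,t)$. By (3), $G_j\le X_j$ everywhere.

**Lemma 4.** For each $\varepsilon>0$ there is $K$ with the following property. Fix $\tau\in(0,1]$, let $t=\tau T$, let $j$ be near $k$, and let $s$ be large. With probability at least $1-\varepsilon$, for every $y$ there is an $x$ with
$$G_j(x,y)\ge-Ks,\qquad|y-x-v_jt|\le K\sqrt\tau\,N.$$

*Proof.* Let $m=\lceil s/\sqrt\tau\rceil$. Choose $K_1\ge3$ so that each of $X_j,X_{j-m},X_{j+m}$ exceeds $K_1s$ with probability at most $\varepsilon/4$. By (1) and $G_{j\pm m}\le X_{j\pm m}$, the event
$$\mathcal A=\Big\{G_j(x,y)\le2K_1s-\frac{2s|y-x-v_jt|}{\sqrt\tau N}\ \text{ for all }x,y\Big\}$$
has probability at least $1-\varepsilon/2$.

Let $\mathcal B\subset\mathcal A$ be the event that, in addition, $\max_xG_j(x,y)<-2K_1s$ for some $y$. On $\mathcal B$, choose such a $y$ as a function of $G$. Apply (7) to the path $\varphi$ of §3 and discard the negative terms. There are at most $j$ peaks per period, and on $\mathcal A$ the contributions of distant periods decay geometrically. So on $\mathcal B$,
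$$\mathbb E\big[q^{-(\tilde\varphi(y)-\ell_j(y,t))/2}\,\big|\,G\big]\le CK_1j\,q^{K_1s}.$$
We have $j=O(s^2)$. Markov's inequality therefore shows that, on $\mathcal B$, the inequality $\tilde\varphi(y)-\ell_j(y,t)<-K_1s$ has conditional probability at least $1/2$. Since $\tilde\varphi$ has the law of $\varphi_t$,
$$\mathbb P(\mathcal B)\le2\,\mathbb P(X_j>K_1s)\le\varepsilon/2.$$
On $\mathcal A\setminus\mathcal B$ the conclusion holds with $K=2K_1$. ∎

**Lemma 5 (flattening).** For $\tau\in(0,1]$ and $\varepsilon>0$ there is $B$ such that, for $j$ near $k$, large $s$, and every $h\in\mathcal H_j$,
$$\mathbb P(h_{\tau T}\text{ is $B$-flat})\ge1-\varepsilon.$$

*Proof.* Let $t=\tau T$. Translate so that $\max\hat h=\hat h(0)=0$. By (3) and (5),
$$G_j(0,y)\le h_t(y)-\ell_j(y,t)\le X_j.$$
For a large constant $K$, put $m=\lceil(K+1)s/\tau\rceil$ and $i=j-m$. With probability at least $1-\varepsilon$, the following three statements hold.

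- $X_i,X_j\le Ks$.
- The conclusion of Lemma 4 holds for $i$.
- Some $y_0$ satisfies $|y_0-v_jt|\le KN$ and $G_j(0,y_0)\ge-Ks$.

The third statement uses Lemma 4 and the symmetry in Lemma 3.

Take any $y$ with $KN\le y-v_jt\le(K+1)N$, so that $y\ge y_0$. By (1), $(v_i-v_j)t\ge(2K+2)N$. Hence the point $x$ that Lemma 4 gives for $i$ and $y$ is negative. By (6),
$$G_i(0,y)-G_i(0,y_0)\ge G_i(x,y)-G_i(x,y_0)\ge-2Ks.$$
It follows that $G_j(0,y)\ge-3Ks-2m(2K+1)$ over a whole period. ∎

## 5. Dynamics among second-class particles

Let $m\ge1$, and let $f^\pm\in\mathcal H_{j\pm m}$ be such that $f^+-f^-$ is nondecreasing and even-valued. The sites where their configurations differ are the *second-class particles*. Put
$$\lambda_t=(f_t^+-f_t^-)/2,\qquad\mu_t=(f_t^++f_t^-)/2.$$
The function $\lambda_t$ maps $\mathbb Z$ onto $\mathbb Z$ and increases by one at each second-class particle. We call its values *labels*.

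The configuration of $h\in\mathcal H_j$ lies between those of $f^-$ and $f^+$ exactly when $h=\mu_0+\Phi\circ\lambda_0$ for a $2m$-periodic path $\Phi$. The dynamics preserves this condition, so
$$h_t=\mu_t+\Phi_t\circ\lambda_t$$
for a $2m$-periodic path $\Phi_t$.

Call the label $i$ *active* at time $t$ if $\lambda_t^{-1}(i)$ is a single site $x$. Equivalently, both $x$ and $x+1$ hold second-class particles. Let $r_t(i)$ be the indicator that $i$ is active.

The value $\Phi_t(i)$ can be read at any site of $\lambda_t^{-1}(i)$. It can therefore change only when $i$ is active and a clock rings at its site. Such a ring leaves $f^\pm$ unchanged and updates $\Phi$ at $i$ by the usual rule.

We may thus construct the process from two independent families of clocks. The first is used at the bonds that do not join two second-class particles. The second is indexed by labels modulo $2m$ and is used at active labels. The trajectories of $f^\pm$ depend only on the first family. Let $\mathcal F$ be the $\sigma$-field that these trajectories generate. *Given $\mathcal F$, the path $\Phi_t$ is an ASEP height function with rates $r_t(i)$ and $qr_t(i)$.*

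Suppose that $|f^\pm-\ell_{j\pm m}(\cdot,0)|\le Bs$, and put $Z=Bs+\max(X_{j-m},X_j,X_{j+m})$. At time $t=\tau T$, (1) and (3) give
$$\Big|\lambda_t(y)-\frac{2m}N(y-v_jt)\Big|\le Z\quad\text{for all }y.\tag{9}$$
If also $|\hat h|\le Bs$, they give
$$\big|\Phi_t(i)+2\tau m^2/s\big|\le2Z\quad\text{for all }i.\tag{10}$$

The next lemma converts such estimates into exact agreement of paths. Let $\Psi_t$ be the label path started from $\Psi(i)=(i\bmod2)$, and put $\psi_t(i)=\mathbb E[\Psi_t(i)\mid\mathcal F]$.

**Lemma 6.** Let $h=\mu_0+\Phi\circ\lambda_0$ and $h'$ belong to $\mathcal H_j$, with $h'-h$ nonnegative and even-valued. Let $S=\{x:h(x)\ne h'(x)\}$, and suppose that $h'-\mu_0\le b$ on $S$. For a number $b'$, let $E_i$ be the event that $\Phi_t(i)\ge-b'$ and that $h_t\ne h'_t$ somewhere on $\lambda_t^{-1}(i)$. Then
$$\mathbb P(E_i\mid\mathcal F)\le Cq^{-(b+b')/2}\min\big\{q^{\operatorname{dist}(i,\lambda_0(S))/2},\ e^{\theta\psi_t(i)}\big\},$$
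where $\theta>0$ depends only on $q$.

*Proof.* Define
$$\Phi'(i)=\max_x\big(h'(x)-\mu_0(x)-|i-\lambda_0(x)|\big).$$
This is a periodic path, $\Phi'-\Phi$ is nonnegative and even-valued, and $h'\le\mu_0+\Phi'\circ\lambda_0$. By monotonicity, $\Phi'_t(i)\ge\Phi_t(i)+2$ on $E_i$. Hence
$$z_t(i):=\mathbb E\big[q^{-\Phi'_t(i)/2}-q^{-\Phi_t(i)/2}\,\big|\,\mathcal F\big]\ge(q^{-1}-1)\,q^{b'/2}\,\mathbb P(E_i\mid\mathcal F).$$
If $\Phi'(i)>\Phi(i)$, the maximum defining $\Phi'(i)$ is attained in $S$. Therefore
$$z_0(i)\le q^{-b/2}q^{\operatorname{dist}(i,\lambda_0(S))/2}.$$
The calculation after (8) gives
$$\partial_tz_t(i)=r_t(i)\big[\sqrt q\,(z_t(i-1)+z_t(i+1))-(1+q)z_t(i)\big].\tag{11}$$
The off-diagonal coefficients are nonnegative, so the comparison principle applies.

Positive constants are supersolutions, so $z_t\le q^{-b/2}$. Between consecutive points $i_1<i_2$ of $\lambda_0(S)$, compare $z$ with the stationary solution
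$$q^{-b/2}\big(q^{(i-i_1)/2}+q^{(i_2-i)/2}\big).$$
This proves the first bound.

For the second, choose $\theta>0$ with $2\sqrt q\,e^\theta+2\theta\le1+q$. The function $\psi_t$ is $1$-Lipschitz, and $\partial_t\psi_t(i)\ge-2r_t(i)$. It follows that $e^{\theta\psi_t}$ is a supersolution of (11). It is at least $1$ at time $0$, so $z_t\le q^{-b/2}e^{\theta\psi_t}$. ∎

**Lemma 7 (locality).** For $B,\varepsilon>0$ there is $\tau_0\in(0,1]$ with the following property. Fix $\tau\in(0,\tau_0]$, let $t=\tau T$, let $j$ be near $k$, and let $s$ be large. Suppose $h,h'\in\mathcal H_j$ are $B$-flat and agree for $|x-x_0|\le N/5$. Then, with probability at least $1-\varepsilon$,
$$h_t(y)=h'_t(y)\quad\text{whenever }|y-x_0-v_jt|\le N/10.$$

*Proof.* Assume $x_0=0$ and $h(0)=0$, so that $|\hat h|,|\hat h'|\le Bs$. By monotonicity we may replace the two paths by their minimum and maximum. So assume $h\le h'$.

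Let $m=\lfloor As\rfloor$, with $A$ to be chosen. Obtain $f^\pm$ from $h$ by evenly adding or removing $m$ particles around the cycle, with $f^\pm(0)=0$. Then $\lambda_0(x)=2mx/N+o(s)$ and $\Phi=o(s)$. Estimates (9) and (10) apply with $B+1$ in place of $B$. Choose $K=K(B,\varepsilon)$ so that $\mathbb P(Z>Ks)\le\varepsilon/2$, and set
$$A=5(3K+2B+6),\qquad\tau_0=A^{-2}.$$

Apply Lemma 6 with $b=(2B+1)s$ and $b'=(2K+2)s$. On $\{Z\le Ks\}$, (10) gives $\Phi_t\ge-b'$. On the same event, (9) shows that every $y$ in the conclusion has a label $i$ with $|i|\le m/5+Ks$. For these labels,
$$\operatorname{dist}(i,\lambda_0(S))\ge m/5-(K+1)s\ge b+b'+s.$$
So the sum of $\mathbb P(E_i)$ over them is $O(sq^{s/2})=o(1)$. ∎

Different densities have different characteristic speeds. Together with locality, this forces configurations to become ordered.

**Lemma 8 (ordering).** For $B,\varepsilon>0$ there is $\tau_1>0$ with the following property. Fix $\tau\in(0,\tau_1]$, put $m=\lfloor s/(4\tau)\rfloor$, let $j$ be near $k$, and let $s$ be large. If $\eta$ and $\eta'$ are $B$-flat, with $j$ and $j+m$ particles respectively, then
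$$\mathbb P(\eta_{\tau T}\le\eta'_{\tau T})\ge1-\varepsilon.$$

*Proof.* We build an ordered pair $\xi\le\xi'$. On the half-cycle $|x|\le N/4$, let $\xi=\eta$, and obtain $\xi'$ from it by evenly adding $\lfloor m/2\rfloor$ particles. On the other half, let $\xi'=\eta'$, and obtain $\xi$ from it by evenly removing $\lceil m/2\rceil$ particles.

The two particle numbers differ by $m$, and that of $\xi$ is within $Bs+o(s)$ of $j$. Add or remove common particles in $N/5<x<N/4$ to make the numbers exactly $j$ and $j+m$. Both configurations are then $6B$-flat. Moreover, $\xi=\eta$ within distance $N/5$ of $0$, and $\xi'=\eta'$ within distance $N/5$ of $\lfloor N/2\rfloor$.

Apply Lemma 7, with parameters $6B$ and $\varepsilon/12$, to the pairs $(\eta,\xi)$ and $(\eta',\xi')$. For $t=\tau T$, (1) gives
$$N/2+v_{j+m}t=v_jt+o(N),$$
so the two arcs of agreement have almost the same centre. Hence, with probability at least $1-\varepsilon/6$,
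$$\eta_t=\xi_t\le\xi'_t=\eta'_t\quad\text{on }|y-v_jt|\le N/11.$$
Six rotations of this construction cover the cycle. ∎

## 6. Coalescence at a shock

Let $\Lambda(x)=\operatorname{dist}(x/N,\mathbb Z)$. Define the set of *tents*
$$\mathcal T_j(H,B)=\{\eta\text{ with $j$ particles}:\ \operatorname{osc}(\hat h-2Hs\Lambda)\le Bs\}.$$

**Lemma 9.** There is $\delta=\delta(q)\in(0,1/4)$ with the following property. Fix $B$, fix $H\ge H_0(B)$, and let $s$ be large. Suppose $\eta,\eta'\in\mathcal T_k(H,B)$ agree wherever $\Lambda>\delta$. Then they coincide at time $t=T/(16H)$ with probability at least $1/2$.

*Proof.* In this proof, the constants in $O(s)$ depend on $B$ and $q$, but not on $H$.

Normalize the heights so that they agree where $\Lambda>\delta$, and so that $\hat h$ and $\hat h'$ are within $Bs$ of $2Hs\Lambda$. As before, we may assume $h\le h'$. Put $m=\lfloor Hs\rfloor$. Obtain $f^+$ from $h$ by evenly adding $m$ particles in $(-N/2,0]$. Obtain $f^-$ by evenly removing $m$ particles in $(0,N/2]$. Set $f^\pm(0)=h(0)$.

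Then $|f^\pm-\ell_{k\pm m}(\cdot,0)|\le(B+1)s$, and $h(x)=f^\pm(x)$ for $0\le\pm x<N/2$. Also
$$\lambda_0(x)=2mx/N+o(s),\qquad \Phi(i)=|i|\ \text{ for }|i|\le m.$$
In Lemma 6 we may therefore take $b=2\delta m+O(s)$. We use (9) and (10) with $B+2$ in place of $B$. For $\tau=1/(16H)$,
$$2\tau m^2/s=m/8+o(s),\qquad(v_k-v_{k\pm m})t=\pm N/8+o(N).$$

Choose $K=K(B)$ so that the following hold simultaneously with probability at least $3/4$:

- $Z\le Ks$;
- $\mathbb E[Z\mid\mathcal F]\le Ks$;
- the conclusion of Lemma 4 holds for both $k+m$ and $k-m$.

We first show that $\Phi_t\ge-O(s)$ on this event. Let $y_\pm=\lfloor v_kt\pm N/4\rfloor$. For large $H$, the points $x_\pm$ that Lemma 4 gives for $k\pm m$ and $y_\pm$ lie within $N/10$ of $\pm3N/8$. Thus $h(x_\pm)=f^\pm(x_\pm)$. By (5) and (3),
$$h_t(y_\pm)\ge\ell_{k\pm m}(y_\pm,t)-O(s)\ge f_t^\pm(y_\pm)-O(s).$$
By (9), the labels $i_\pm=\lambda_t(y_\pm)$ equal $\pm m/2+O(s)$. Since $f_t^\pm=\mu_t\pm\lambda_t$, the last display says that $\Phi_t(i_\pm)\ge m/2-O(s)$. Modulo $2m$, every label is within $m/2+O(s)$ of $i_+$ or $i_-$. Hence $\Phi_t\ge-b'$ everywhere, for a deterministic $b'=O(s)$.

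Next, (10) applied to $\Psi$ shows that $\psi_t\le-m/8+O(s)$ whenever $\mathbb E[Z\mid\mathcal F]\le Ks$. On that $\mathcal F$-measurable event, Lemma 6 gives
$$\sum_{i\bmod 2m}\mathbb P(E_i\mid\mathcal F)\le 2m\,q^{-\delta m}\exp\big(-\theta m/8+O(s)\big).$$
Choose $\delta$ with $q^{-\delta}\le e^{\theta/16}$, and then take $H$ large. The right side tends to zero as $s\to\infty$. So $h_t=h'_t$ with probability at least $3/4-o(1)$. ∎

## 7. The location of stationary second-class particles

The next lemma uses the matrix ansatz of [DJLS] in the queueing form of [Ma].

**Lemma 10.** Let $1\le m=O(s)$. Let $\eta^-\le\eta^+$ have the stationary law for ordered pairs with $k-m$ and $k+m$ particles. One can add to the probability space a configuration $\alpha$, with law $\pi_{k-m}$ and independent of $\eta^+$, so that the following holds with probability $1-o(1)$ as $s\to\infty$. Every site $x$ with $\eta^-(x)\ne\eta^+(x)$ satisfies
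$$\hat h^-(x)\le\min\hat h^-+\operatorname{osc}\hat h^\alpha+2s.\tag{12}$$

*Proof.* Consider matrices indexed by the nonnegative integers, with nonzero entries
$$\mathsf A_{r,r}=q^r,\qquad\mathsf U_{r-1,r}=1-q^r,\qquad\mathsf V_{r+1,r}=1.$$
They satisfy $\mathsf{UV}-q\mathsf{VU}=(1-q)\mathsf I$, $\mathsf{UA}=q\mathsf{AU}$ and $\mathsf{AV}=q\mathsf{VA}$. Set
$$\mathsf W_0=\mathsf I+\mathsf V,\qquad\mathsf W_1=\mathsf A,\qquad\mathsf W_2=\mathsf I+\mathsf U,\qquad\gamma_a=(1-q)(a-1).$$
Then, for $a>b$,
$$\mathsf W_a\mathsf W_b-q\mathsf W_b\mathsf W_a=\gamma_a\mathsf W_b-\gamma_b\mathsf W_a.$$
Give the pair $(\eta^-,\eta^+)$ the weight $\operatorname{tr}\prod_{x=1}^N\mathsf W_{\eta^-(x)+\eta^+(x)}$. This is finite because at least one factor is $\mathsf A$. By the last relation, the stationarity equations for these weights telescope around the cycle. The weights are therefore proportional to the stationary law.

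Expand the factors $\mathsf I+\mathsf U$ and $\mathsf I+\mathsf V$, and define $\alpha$ by this table.

| $(\eta^-,\eta^+,\alpha)$ at $x$ | $(1,1,1)$ | $(1,1,0)$ | $(0,1,0)$ | $(0,0,0)$ | $(0,0,1)$ |
|---|---|---|---|---|---|
| factor | $\mathsf I$ | $\mathsf U$ | $\mathsf A$ | $\mathsf I$ | $\mathsf V$ |

Also expand the trace as a sum over index sequences $Q(0),\dots,Q(N)\ge0$ with $Q(0)=Q(N)$. After normalization, this gives a joint law for $(\eta^-,\eta^+,\alpha,Q)$, in which
$$Q(x)-Q(x-1)=\eta^-(x)-\alpha(x).$$
So $\alpha$ has $k-m$ particles, and $\hat h^--\hat h^\alpha-2Q$ is constant.

Put $\mathsf P=\mathsf U+\mathsf A$. The total weight of a given pair $(\eta^+,\alpha)$ is the trace of a word in $\mathsf P$ and $\mathsf V$, with $2m$ more letters $\mathsf P$ than $\mathsf V$. We claim that this trace always equals
$$\operatorname{tr}\mathsf P^{2m}=(1-q^{2m})^{-1}.$$
Use induction on the number of letters $\mathsf V$. A cyclic word containing $\mathsf V$ contains the pair $\mathsf{PV}$, and $\mathsf{PV}=q\mathsf{VP}+(1-q)\mathsf I$. By the induction hypothesis, the error in the claim for this word is $q$ times the error for another word with the same letters. There are finitely many such words, so the maximal error is zero. This proves the claim. Thus $\eta^+$ and $\alpha$ are independent and uniform.

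The columns of $\mathsf P$ and $\mathsf V$ sum to one. For fixed $(\eta^+,\alpha)$, the weights of the sequences $Q$ are therefore path probabilities of a Markov chain run backwards from $Q(N)=r$. There are at most $k+m$ factors $\mathsf P$, so $Q\ge r-k-m$ throughout. The probability of using a factor $\mathsf A$ at a level $s$ or higher is at most $(k+m)q^{\max(s,\,r-k-m)}$. The sum of this over $r$ is $O(k^2q^s)=o(1)$, while the total weight is at least $1$.

So, with probability $1-o(1)$, we have $Q(x)<s$ at every second-class particle. Since $Q\ge0$ everywhere, this implies (12). ∎

## 8. The coupling

**Proposition 11.** For each $\tau\in(0,1]$ there is $p>0$ such that, for large $s$, any two configurations $\eta,\eta'$ with $k$ particles coincide at time $4\tau T$ with probability at least $p$.

*Proof.* Take $B$ from Lemma 5, with $\varepsilon=1/20$. Take $\tau'\in(0,\tau]$ to which Lemma 8 applies, with this $B$ and $\varepsilon$. Put $m=\lfloor s/(4\tau')\rfloor$. Alongside $\eta$ and $\eta'$, run a stationary pair $\eta^-\le\eta^+$ with $k-m$ and $k+m$ particles.

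**Trapping.** At time $\tau T$, all four configurations are $B$-flat, except with probability $4/20$. Apply Lemma 8 to the four pairs $(\eta^-,\eta)$, $(\eta,\eta^+)$, $(\eta^-,\eta')$ and $(\eta',\eta^+)$. By stationarity, $\eta^+$ is $B$-flat with probability at least $19/20$ at any fixed time. So, with probability at least $1/2$, at time $(\tau+\tau')T$ the configuration $\eta^+$ is $B$-flat and
$$\eta^-\le\eta\le\eta^+,\qquad\eta^-\le\eta'\le\eta^+.\tag{13}$$
Once (13) holds, it holds forever.

**Forming a tent.** Write $\pi=\pi_{k+m}$ and $\mathcal T=\mathcal T_{k+m}$. We claim that every $B$-flat configuration $\xi$ with $k+m$ particles satisfies
$$\mathbb P\big(\xi_{\tau T}\in\mathcal T(H,2B+1)\big)\ge\tfrac12\,\pi(\mathcal T(H,1)).\tag{14}$$
To prove this, run a stationary copy $\zeta$ with the same clocks. Its time reversal is a mirror-image ASEP, so Lemma 5 applies to the reversal. Thus, given $\zeta_{\tau T}$, the configuration $\zeta_0$ is $B$-flat with probability at least $1/2$. On that event, $\operatorname{osc}(h^\xi-h^\zeta)\le2Bs$ at time $0$. By monotonicity this bound persists, and (14) follows.

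Consequently, at time $t_*=(2\tau+\tau')T$, the event
$$\mathcal A=\{(13)\text{ holds and }\eta^+\in\mathcal T(H,2B+1)\}$$
has probability at least $\frac14\pi(\mathcal T(H,1))$.

**Locating the discrepancies.** The pair $(\eta^-,\eta^+)$ has its stationary law at time $t_*$. Attach to it the configuration $\alpha$ of Lemma 10.

A Brownian bridge can be written as $\beta(u)=\chi\operatorname{dist}(u,\mathbb Z)+\beta^\circ(u)$. Here $\chi$ is standard normal, and $\beta^\circ$ is independent of $\chi$ and consists of two bridges on the two halves of $[0,1]$. The invariance principle therefore gives, for fixed large $H$,
$$\liminf_{s\to\infty}\pi(\mathcal T(H,1))\ge e^{-H^2/2-CH},$$
$$\limsup_{s\to\infty}\pi(\mathcal T(H,2B+1))\le e^{-(H-2B-1)^2/2}.$$
With $\delta$ from Lemma 9, the bound $\mathbb P(\max|\beta|\ge r)\le2e^{-2r^2}$ gives
$$\limsup_{s\to\infty}\mathbb P(\operatorname{osc}\hat h^\alpha\ge\delta Hs)\le2e^{-\delta^2H^2/8}.$$
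Since $\alpha$ and $\eta^+$ are independent,
$$\liminf_{s\to\infty}\mathbb P\big(\mathcal A,\ \operatorname{osc}\hat h^\alpha<\delta Hs\big)\ge\tfrac14e^{-H^2/2-CH}-2e^{-(H-2B-1)^2/2-\delta^2H^2/8}.$$
The right side is positive for every sufficiently large fixed $H$. We may also require (12), at a cost of $o(1)$.

We have $\operatorname{osc}(\hat h^+-\hat h^-)\le4m\le s/\tau'$. So, on this event, (12) and the tent condition show that each second-class particle $x$ satisfies
$$2H\Lambda(x)\le\delta H+2B+3+1/\tau'.$$
For large $H$, this forces $\Lambda(x)\le\delta$. By (13), $\eta$ and $\eta'$ then agree wherever $\Lambda>\delta$. Both belong to $\mathcal T_k(H,B')$, where $B'=2B+1+1/\tau'$ does not depend on $H$.

**Coalescence.** Fix $H$ large enough for the preceding steps, with $H\ge H_0(B')$ and $1/(16H)\le\tau$. By Lemma 9, the two copies coalesce within a further time $\tau T$, with conditional probability at least $1/2$. ∎

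## 9. Proof of Theorem 1

### Part (a)

Proposition 11 covers all sufficiently large $k$, so we first treat each fixed $k$.

Suppose $\eta$ and $\eta'$ differ by the position of one particle. Apply §5 with $m=1$, taking for $f^-$ and $f^+$ the paths of $\eta\wedge\eta'$ and $\eta\vee\eta'$. Normalize all heights to vanish at $0$. Then $|\Phi_0|\le1$.

At time $\tau T$, (10) gives $|\Phi_t+2\tau/s|\le2Z$, and Proposition 2 gives $\mathbb EZ^2\le C_k(1+\tau)$. For $\tau$ large in terms of $k$, it follows that $\mathbb P(\Phi_t=\Phi_0)\le1/(2k)$. But $\Phi$ can change only when a clock rings on a bond joining the two second-class particles, and such a ring makes the two copies equal.

Any two configurations are joined by a chain of at most $k$ such pairs. They therefore coalesce by time $C_kN^2$ with probability at least $1/2$.

Combining this with Proposition 11 and the Markov property, we obtain, for all $1\le k<N$,
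$$\mathbb P(\eta_t\ne\eta'_t)\le C\exp\big(-c\sqrt{\min(k,N-k)}\;t/N^2\big).\tag{15}$$

Now consider $M$ species. The projections $\mathbf 1\{\sigma>i\}$, for $1\le i<M$, are ordinary ASEPs driven by the same clocks, and together they determine $\sigma$. Let $\kappa_i$ be the smaller of the numbers of particles and holes in the $i$th projection. Then $\min_i\kappa_i=\kappa$, and each value occurs at most twice among the $\kappa_i$.

Put $r=c\sqrt\kappa\,t/N^2$. For $r\ge1$,
$$\sum_{i=1}^{M-1}e^{-r\sqrt{\kappa_i/\kappa}}\le\min\Big\{Me^{-r},\ 2\sum_{l\ge\kappa}e^{-r\sqrt{l/\kappa}}\Big\}\le C\min(M,\kappa)\,e^{-r}.$$
A union bound using (15) proves the coupling estimate. For $r<1$ it is trivial.

If $g$ is an eigenfunction with eigenvalue $z\ne0$, then $g$ is nonconstant and
$$e^{zt}\big(g(\sigma)-g(\sigma')\big)=\mathbb E\big[g(\sigma_t)-g(\sigma'_t)\big].$$
Letting $t\to\infty$ gives the bound on $\operatorname{Re}z$.

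### Part (b)

By projection, it suffices to treat $M=2$ and $k=\kappa$.

First let $k$ be large. By (2), choose $B$ so that a stationary configuration $\eta$ is $B$-flat with probability at least $1-\varepsilon/5$. When it is $B$-flat, obtain $\eta'$ by moving $r=\lceil2Bs\rceil$ particles from $(0.72N,0.78N)$ to $(0.22N,0.28N)$. Otherwise put $\eta'=\eta$.

In the first case $\eta'$ is $6B$-flat. Also, $h'-h$ equals $0$ within distance $N/5$ of $0$, and equals $2r$ within distance $N/5$ of $\lfloor N/2\rfloor$. Apply Lemma 7 at both places, with error probability $\varepsilon/5$ and a small fixed $\tau$.

With probability at least $1-4\varepsilon/5$, at time $t=\tau T$ we have $\operatorname{osc}(h'_t-h_t)\ge4Bs$, while $h_t$ is $B$-flat. Then $h'_t$ is not $B$-flat, and this event has stationary probability at most $\varepsilon/5$. Hence $d(\tau T)\ge1-\varepsilon$.

Now fix $k$, and start from evenly spaced particles. Until two of them are adjacent, they are independent random walks with drift $1-q$. Let $\gamma<1/(4k)$. By Doob's inequality, with probability at least $1-2kt/(\gamma N)^2$, each particle stays within $\gamma N$ of its drifted starting point up to time $t$. Under $\pi_k$, a given arc of radius $\gamma N$ contains a particle with probability at most $3\gamma k$, for large $N$. Taking $\gamma$ small, and then $t/N^2$ small, completes the proof of (b).

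### Part (c)

For large $\kappa$, apply Proposition 11 to the $M-1$ projections in turn, allowing time $\tau N^2/(M\sqrt\kappa)$ for each. They all coalesce with probability bounded below in terms of $\tau$, $M$ and $q$.

It remains to treat $M=2$ with $k$ fixed. Map $\mathbb Z_N^k$ onto the configurations by placing particle $i$ at the first free site at or after $x_i$. The fibres of this map have size at most $C_k$. It sends neighbours to configurations at graph distance at most $C_k$. Both graphs have degree at most $2k$.

Pulling functions back along this map therefore transfers the standard Nash inequality on the discrete torus (see [DS]). In counting norms, it reads
$$\|g\|_2^{2+4/k}\le C_k\big(\mathcal E(g)+N^{-2}\|g\|_2^2\big)\|g\|_1^{4/k},$$
where $\mathcal E$ is the Dirichlet form of the symmetrized exclusion process.

The uniform measure is stationary, so the law $p_t$ of the ASEP satisfies $\frac d{dt}\|p_t\|_2^2=-2\mathcal E(p_t)$. Integrating gives $\|p_t\|_2^2\le C_kt^{-k/2}$ for $t\le N^2$.

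We may assume $\tau\le1$. At time $\tau N^2/\sqrt k$, the density $\rho=p_t/\pi_k$ then satisfies $\pi_k(\rho^2)\le C_{k,\tau}$. By Cauchy–Schwarz,
$$1\le\pi_k(\rho\wedge1)\;\pi_k\big(\rho\,(\rho\vee1)\big)\le\big(1-\|p_t-\pi_k\|_{\rm TV}\big)(1+C_{k,\tau}).$$
This proves (c) and completes the proof of Theorem 1. ∎
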